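\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{rems}[equation]{Remarks}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ab}{\overline{\mathcal{A}}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\GG}{\mathbf{\Gamma}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\JJ}{\mathbf{J}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\dens}{\operatorname{dens}}

\begin{document}

\title[The simple angle set]{Rigidity of the simple angle set of a closed hyperbolic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mondal showed that a closed hyperbolic surface can be recovered from its length-angle spectrum, which lists, for each pair of simple closed geodesics, their lengths and the ordered sequence of angles at which they meet. We show that the lengths, the ordering, the multiplicities and the grouping by pairs can all be discarded. The set of real numbers that occur as angles between simple closed geodesics determines the surface up to isometry, and so does any nonempty open piece of the closure of this set.
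\end{abstract}

\maketitle

\section*{Introduction}
Throughout, $S$ and $S'$ are closed connected orientable hyperbolic surfaces. Such a surface is determined by the lengths of its closed geodesics when each length is labelled by a homotopy class. We study what can be recovered from measurements that carry no labels.

\subsection*{Rigidity from lengths}
The unmarked length spectrum determines a generic surface, by Wolpert \cite{W}, but not every surface, by Vign\'eras \cite{V} and Sunada \cite{Su}. For the lengths of simple closed geodesics, generic rigidity was proved by Baik, Choi and Kim \cite{BCK}. See \cite{BLS} for variations on these theorems and \cite{ALLM} for the case of covers.

\subsection*{Rigidity from angles}
Mondal \cite{Mo1} obtained a result for every surface by adding angles. For simple closed geodesics $\gamma,\delta$, let $\Theta(\gamma,\delta)$ be the sequence of their angles of intersection, in cyclic order along $\gamma$. His theorem says that two surfaces of equal genus are isometric if they have the same collection of triples $(\ell(\gamma),\ell(\delta),\Theta(\gamma,\delta))$.

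Angles between arbitrary closed geodesics were studied by Mondal \cite{Mo2} and by McShane \cite{Mc2}, who used them to show that almost every Fuchsian surface group is determined up to commensurability by its axes. As McShane points out, commensurable surfaces have the same set of such angles.

\subsection*{The simple angle set}
Let $\A(S)\subset(0,\pi)$ be the set of numbers that occur as an angle at an intersection point of two simple closed geodesics of $S$. Each intersection contributes two supplementary angles. We keep no record of which geodesics produce an angle, or of how often it occurs. Let $\Ab(S)$ be the closure of $\A(S)$ in $(0,\pi)$.

\begin{thm*}
If $\A(S)=\A(S')$, then $S$ and $S'$ are isometric. More generally, they are isometric whenever there is an open interval $I\subset(0,\pi)$ with
\[
\Ab(S)\cap I=\Ab(S')\cap I\neq\emptyset .
\]
\end{thm*}

\begin{rems}
$(i)$ The genera are not assumed to be equal, and the isometry may reverse orientation. The theorem contains that of \cite{Mo1}, which is not used in the proof.

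$(ii)$ Dehn twisting produces arbitrarily small angles. So, for any $\epsilon>0$, the angles smaller than $\epsilon$ determine $S$. By Theorem \ref{size} below, $\A(S)$ has no isolated points, so one may also forget finitely many angles.

$(iii)$ Finite covers show that the word ``simple'' cannot be removed, and that equality cannot be weakened to an inclusion $\A(S)\subset\A(S')$.
\end{rems}

Here is the idea of the proof. An angle gives no bound on the lengths of the geodesics that form it, so we cannot follow individual curves from $S$ to $S'$. We study the small scale structure of $\Ab(S)$ instead. By Birman and Series \cite{BS} this set is very thin, and we measure it on a logarithmic scale, as Zhu and Bonahon \cite{ZB} did for the space of laminations. This already gives the genus.

\begin{thm}\label{size}
Let $S$ have genus $g$, and let $I$ be an open interval that meets $\A(S)$ and has closure in $(0,\pi)$. The least number of intervals of length $e^{-T}$ that cover $\A(S)\cap I$ is $T^{12g-10+o(1)}$ as $T\to\infty$.
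\end{thm}

An angle is a function of two geodesics of $\HH$, and the exponent in Theorem \ref{size} is as large as the number of pairs allows. We use this to find short intervals in which $\Ab(S)$ is, up to very small errors, an injective image of a product of two families of simple geodesics on $S$, and also of such a product on $S'$. We then show that the factors correspond. Since angles are preserved, the correspondence comes from an isometry of $\HH$. Finally we read off elements of the Fuchsian group from the gaps between simple geodesics that were found by McShane \cite{Mc1} and Mirzakhani \cite{Mi1}. As in \cite{Mo1}, high powers of Dehn twists and spiralling geodesics are used to locate closed curves.

\subsection*{Structure of the article}
Section 1 sets up a coding of simple geodesics and a field in which the small errors become zero. In \S2 we prove that an open family of simple geodesics over this field determines the surface. Theorem \ref{size} is proved in \S3, the two products are found in \S4, and the Main Theorem is proved in \S5. The Appendix contains two topological lemmas.

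\section{Preliminaries}
Write $S=\HH/\Gamma$, let $g$ be its genus, and put $D=6g-5$. Objects attached to $S'$ carry a prime. Fix $o\in\HH$. \emph{Near $o$} means within a fixed distance of $o$, larger than the diameters of the surfaces. The positive constants $c,C$ may change from line to line, and $x\asymp y$ means $c\le |x/y|\le C$. We use the same letter for a closed geodesic and for an element of $\Gamma$ that represents it.

\subsection{Itineraries}
We write $\xi=(b,a)$ for the geodesic of $\HH$ oriented from $b$ to $a$. Using the visual distance from $o$, put $d(\xi,\xi_1)=\max(|a-a_1|,|b-b_1|)$. Let $\theta(\xi,\zeta)\in(0,\pi)$ be the angle between two crossing oriented geodesics. Since $\tan^2(\theta/2)$ is a cross-ratio, $\theta$ is a smooth function of the four endpoints, and none of its four partial derivatives vanishes.

Let $K$ be the closure of the set of oriented lifts of simple closed geodesics. No element of $K$ crosses one of its $\Gamma$-translates. By compactness, $\Ab(S)$ is the set of angles between crossing elements of $K$, and we may take the crossing to be near $o$.

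The geodesics of $K$ cover a closed nowhere dense subset of $S$ \cite{BS}. Fix a simplicial geodesic triangulation of $S$ with vertices outside this subset, and lift it to $\HH$. Geodesics of $K$ keep a definite distance from the vertices and cross the edges at definite angles. The \emph{itinerary} of such a geodesic is the sequence of cooriented edges of $S$ that it crosses. Each letter has two possible successors, a left turn and a right turn. The length of a long segment is comparable to its number of letters.

Consider $\xi,\xi_1\in K$ passing near $o$. If $d(\xi,\xi_1)\le c$, they cross the same edges near $o$. If they first part at distance $s\ge C$ from $o$ in the forward direction, then
\begin{equation}\label{part}
|a-a_1|\asymp e^{-s},
\end{equation}
because at that place the distance between their tangent vectors is bounded above and below. If they never part in this direction, then $a=a_1$. The same holds backwards.

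Order the words of a given length that end in a given letter from left to right, lexicographically, reading them backwards. Strands of a simple geodesic that have different such pasts cross the final edge in this order. A strand about to turn left lies to the left of one about to turn right. Hence, for two such words $u$ and $w$:
\begin{itemize}
\item[(O)] If a geodesic of $K$ contains $u$ followed by a left turn, and $w$ followed by a right turn, then $u\preceq w$.
\end{itemize}

\subsection{Counting}
Mirzakhani \cite{Mi2} proved that the measures $T^{-(6g-6)}\sum_\gamma\delta_{\gamma/T}$, summed over simple closed geodesics, converge to a positive multiple of the Thurston measure on the space of measured laminations. So the simple closed geodesics of length at most $T$ have number $\asymp T^{D-1}$ and total length $\asymp T^D$. Let $m_T$ be the probability measure on $T^1S$ given by arc length along them, with both orientations. If an open set $O\subset T^1S$ contains a vector tangent to a simple closed geodesic $\gamma$, then
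\begin{equation}\label{mass}
\liminf_{T\to\infty} m_T(O)>0 .
\end{equation}
Indeed, the measured laminations close to $\gamma/(2\ell(\gamma))$ give $O$ a definite mass, and they form a set of positive Thurston measure.

\begin{lem}\label{words}
At most $Cn^D$ words of length $n$ occur in $K$. At most $Cn$ of them occur in any one geodesic of $K$.
\end{lem}
\begin{proof}
By Lemma \ref{closing}, each word occurs in one of the $O(n^{D-1})$ simple closed geodesics of length at most $Cn$. This gives the first claim. By (O), in a single geodesic at most one word of given length and last letter is followed by both turns. So the number of words grows by at most $C$ when $n$ grows by one.
\end{proof}

\subsection{Projections and Dehn twists}
The \emph{projection} of one geodesic to another is the length of its orthogonal projection. We use the following bound \cite[Theorem 5.4]{NS}.
\begin{itemize}
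\item[(P)] If two distinct geodesics of $\HH$ cover closed geodesics $\alpha$ and $\beta$, the projection of one to the other is less than $\ell(\alpha)+\ell(\beta)$.
\end{itemize}

\begin{lem}\label{twist}
Let $\tau$ be a lift to $\partial\HH$ of a product of positive powers of left Dehn twists about disjoint simple closed geodesics. Let $n$ be the exponent of the twist about $\alpha$. If $\xi$ crosses a lift $\tilde\alpha$ of $\alpha$ with projection $p$, then $\tau\xi$ crosses $\tau\tilde\alpha$ with projection at least $n\ell(\alpha)-p$.
\end{lem}
\begin{proof}
This is the monotonicity used by Kerckhoff \cite{Ke}. After composing with an element of $\Gamma$, the map $\tau$ is the boundary value of a left earthquake that fixes a region adjacent to $\tilde\alpha=(0,\infty)$. Let $-x<0<y$ be the endpoints of $\xi$. The shear along $\tilde\alpha$ adds $n\ell(\alpha)$ to $\log(y/x)$. The other shears can only increase $y$ and decrease $x$.
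\end{proof}

\subsection{Moderate sequences}
Fix a nonprincipal ultrafilter on $\mathbb N$ and a sequence $t=t_k\to\infty$, which will be chosen in \S4. Statements about sequences are meant for almost every $k$, limits are taken along the ultrafilter, and we usually omit $k$. A real sequence is \emph{moderate} if it is $O(e^{Ct})$ for some $C$, and \emph{negligible} if it is $O(e^{-Nt})$ for every $N$. Moderate sequences modulo negligible ones form Robinson's real closed field $\FF$ \cite{LR}; see \cite{KT} for its use in geometry. It has the valuation
\[
v(x)=-\lim t^{-1}\log|x|.
\]
For $x,y\in\FF^\times$ we write $x\asymp y$ if $|x/y|$ lies between two positive real numbers. The equivalence classes are called \emph{sizes}. They are linearly ordered, and each has a valuation.

A sequence of boundary points defines a point of $\mathbb P^1(\FF)$. A geodesic over $\FF$ is an ordered pair of distinct points. Two geodesics \emph{cross} if their four endpoints are distinct and linked. A geodesic $(b,a)$ is \emph{central} if $|a-b|\asymp1$. Let $\KK$ be the set of geodesics over $\FF$ represented by sequences in $K$. A \emph{ball} is a set $\{\xi_1\in\KK: v(d(\xi,\xi_1))\ge r\}$ with $\xi\in\KK$ central and $r>0$.

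A sequence of isometries is \emph{moderate} if it moves $o$ by $O(t)$. These sequences represent the elements of $\mathrm{PGL}_2(\FF)$. Those with terms in $\Gamma$ give a subgroup $\GG$ that preserves $\KK$, and each $\GG$-orbit in $\KK$ contains a central geodesic. A closed geodesic of $S$ is \emph{moderate} if its length is $O(t)$. We shall often use three facts about $\xi\in\KK$ and $\alpha\in\GG\setminus\{1\}$.
\begin{itemize}
\item[(F1)] No two geodesics in the closure of $\GG\xi$ cross, since crossing is an open condition. If $\xi$ shares an endpoint with the axis of $\alpha$, then this closure contains the axis.
\item[(F2)] The two fixed points of $\alpha$ are distinct over $\FF$, since $\ell(\alpha)\ge c$. Two axes of elements of $\GG$ with a common endpoint over $\FF$ coincide, by (P).
\item[(F3)] If $\xi$ does not cross the axis of $\alpha$ and has projection greater than $\ell(\alpha)+1$ to it, then the two share an endpoint. Otherwise $\xi$ would cross $\alpha\xi$.
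\end{itemize}

Lemma \ref{marking} associates to each moderate simple closed geodesic $\gamma$ a \emph{moderate marking}. It allows us to complete $\gamma$ to any fixed topological configuration of curves, all of them moderate.

\begin{lem}\label{dense}
Every ball contains the axis of an element $\gamma\in\GG$ representing a simple closed geodesic with $\ell(\gamma)\ge t$. It can be chosen separating, and it can be chosen nonseparating. In particular, no ball is a single point.
\end{lem}
\begin{proof}
Apply Lemma \ref{closing} to a long enough word, of length $O(t)$, read around $o$ on a geodesic of the ball. This gives a moderate simple $\alpha$ with axis in the ball. A moderate marking gives a moderate simple curve of the required type that meets $\alpha$ a positive and bounded number of times. Twist it $\lceil Rt/\ell(\alpha)\rceil$ times about $\alpha$. The result $\gamma$ is moderate. By (P) and Lemma \ref{twist}, it has a lift whose projection to the axis of $\alpha$ is at least $(R-C)t$, with $C$ independent of $R$. For large $R$, a translate of this lift by a power of $\alpha$, suitably oriented, lies in the ball. Moreover $\ell(\gamma)\ge t$ by (P).
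\end{proof}

\section{Local rigidity}
In this section we prove the following criterion.

\begin{thm}\label{local}
Suppose that $S$ and $S'$ have the same genus, and that some $M\in\mathrm{PGL}_2(\FF)$ maps a nonempty open subset of $\KK$ onto an open subset of $\KK'$. Then $S$ and $S'$ are isometric.
\end{thm}

\subsection{Detecting spirals}
For $B\subset\mathbb R$, let $\dens B$ be the upper density of the set of $n\in\mathbb N$ such that $B$ meets $[n,n+1)$. For a central $\xi=(b,a)\in\KK$ put
\[
B^+(\xi)=\bigl\{v(|a-a_1|): (b_1,a_1)\in\KK,\ a_1\ne a,\ |b-b_1|\le|a-a_1|\bigr\}.
\]
Define $B^-(\xi)$ by exchanging the two ends. Then $B(\xi)=B^+(\xi)\cup B^-(\xi)$ is the set of valuations of the distances from $\xi$ to the other points of $\KK$.

\begin{lem}\label{spiral}
For each $\epsilon>0$ there is $L$ with the following property. If $\dens B^+(\xi)\ge\epsilon$, then the forward endpoint of $\xi$ is fixed by some $\alpha\in\GG\setminus\{1\}$ with $\ell(\alpha)\le Lt$.
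\end{lem}
\begin{proof}
Number the letters of the forward ray of $\xi$, starting near $o$. By \eqref{part}, for each positive $s\in B^+(\xi)$ some geodesic of $K$ follows this ray up to distance $st+o(t)$ and then turns the other way. By the pigeonhole principle there are such parting positions $p_1<p_2<\cdots$, all at the same letter $e$, where $\xi$ always makes the same turn, say left. We can arrange that $p_{i+1}-p_i\ge ct$ for all $i$, and that $p_{i+1}-p_i\le L_0t$ for infinitely many $i$. Here $L_0$ depends only on $\epsilon$ and $S$.

Fix $R>2L_0$ and put $n=\lceil Rt\rceil$. For large $i$, let $w_i$ be the word of length $n$ that ends at $p_i$. Apply (O) to the geodesic that turns right at $p_i$. It shows that $u\preceq w_i$ for each earlier word $u$ of the ray that has length $n$, ends in $e$, and is followed by a left turn. In particular $w_{i-1}\preceq w_i$.

If $w_{i-1}\neq w_i$, it follows that ``$w_i$ and then left'' occurs for the first time at a position $j\in(p_{i-1}+1,p_i+1]$. The $n$ words of length $2n$ ending at $j,\dots,j+n-1$ are then first occurrences too. By the second part of Lemma \ref{words}, this happens for only finitely many $i$. So $w_i$ is eventually equal to a word $w(R)$, and $w(R)$ has a period at most $L_0t$.

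For $R<R_1$, the word $w(R)$ is a suffix of $w(R_1)$. A word of length at least $p+q$ with periods $p$ and $q$ has period $\gcd(p,q)$ \cite{FW}, so all the $w(R)$ repeat the same cyclic word. This word defines a closed geodesic $\alpha$ of length at most $Lt$, where $L=CL_0$. The segment of $\xi$ that spells $w_i$ has length at least $cRt$. It stays within $O(t)$ of a lift $\tilde\alpha_{i,R}$ of $\alpha$, uniformly in $i$ and $R$.

Letting $R\to\infty$, we see that the closure of $\GG\xi$ contains these lifts. By (F1) and (F3), $\xi$ shares an endpoint with $\tilde\alpha_{i,R}$ when $R$ and $i$ are large. If this is ever the forward endpoint, we are done. Otherwise these lifts all coincide, by (F2). This one line passes within $O(t)$ of the crossing at $p_i$ for every large $i$, so it shares the forward endpoint of $\xi$ as well.
\end{proof}

\subsection{Gaps}
Let $\gamma\in\GG$ represent a simple closed geodesic. After a moderate change of coordinates, $\gamma(z)=\lambda z$ in the upper half-plane, with $\lambda=e^{\ell(\gamma)}$. Put
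\[
\EE=\{a\in\FF: a>0,\ (0,a)\in\KK\text{ or }(\infty,a)\in\KK\}.
\]
For each $k$ define $E\subset\mathbb R_+$ in the same way, using $K$.

Cut $S$ along $\gamma$. Let $P$ be a pair of pants with geodesic boundary and embedded interior, adjacent to the copy of $\gamma$ that faces $\mathbb R_+$. The two seams of $P$ that start on this copy lift to perpendiculars from $(0,\infty)$ to axes $(p_i,q_i)$, $i\in\mathbb Z$, where $p_i<q_i<p_{i+1}$ and $p_{i+2}=\lambda p_i$. The simple orthogeodesic of $P$ from this copy to itself lifts to perpendiculars ending on lifts $(x_i,y_i)$ of $\gamma$, where $q_i<x_i<y_i<p_{i+1}$.

We say that $P$ has \emph{type I} if neither of its other boundary curves is a copy of $\gamma$. Its \emph{gaps} are then the intervals $(q_i,p_{i+1})$. Otherwise $P$ has \emph{type II}. We then number the axes so that those of odd index cover $\gamma$, and the gaps are the intervals $(q_{2i},p_{2i+2})$.

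The geometric content of Mirzakhani's identity \cite[\S\S3--4]{Mi1} is that these gaps, taken over all $P$, are pairwise disjoint and have full measure in $\mathbb R_+$. Her formulas bound the logarithmic length of a gap by $4e^{2\ell(\gamma)-\ell(\partial P)/2}$.

Call a gap \emph{moderate} if its endpoints are distinct positive elements of $\FF$. By the last bound, $\partial P$ is then moderate, so the lines listed above that end in the closed gap are axes of elements of $\GG$. Conversely, if $\partial P$ is moderate, then its gaps at moderate positions are moderate, by (F2).

For $0<q<x<y<p$, let $j(z)=x(z-y)/(z-x)$. This is the half-turn that exchanges $0$ with $y$ and $\infty$ with $x$. Put
\begin{equation}\label{inv}
\Lambda(q,x,y,p)=\frac{j(q)/q}{j(p)/p},\qquad
\delta_{q,x,y}(z)=j\Bigl(\frac{j(q)}{q}\,z\Bigr).
\end{equation}

\begin{lem}\label{gaps}
$(1)$ A moderate gap $(q_i,p_{i+1})$ of type I meets $\EE$ exactly in $x_i$ and $y_i$. Moreover $(0,y_i)\in\KK$, $\delta_{q_i,x_i,y_i}\in\GG$ and $\Lambda(q_i,x_i,y_i,p_{i+1})=\lambda$.

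$(2)$ A moderate gap $(q_0,p_2)$ of type II meets $\EE$ in a finite set that contains $p_1$ and $q_1$. Moreover $\Lambda(q_0,p_1,q_1,p_2)=\lambda^2$.

$(3)$ An interval $[u,u_1]\subset\FF$ with $0<u<u_1$ that misses $\EE$ lies in a moderate gap.

$(4)$ The endpoints of a moderate gap are non-isolated points of $\EE$.
\end{lem}
\begin{proof}
Each of the two seams is homotopic to an arc of $\sigma\cap P$ for some simple closed geodesic $\sigma$. In type I the same is true of the orthogeodesic from $\gamma$ to itself. Twist $\sigma$ more and more about the curves of $\partial P$, to the left or to the right. The limits show that $p_i,q_i\in E$, and in type I that $(0,y_i),(\infty,x_i)\in K$.

Let $r_i$ be the reflection in the seam that leads to $(p_i,q_i)$, and let $r$ be the reflection in the seam between $(p_i,q_i)$ and $(p_{i+1},q_{i+1})$. The elements $\delta=rr_i$ and $\hat\delta=rr_{i+1}$ of $\Gamma$ have these two lines as axes. Both send $0$ to $y_i$ and $\infty$ to $x_i$, and $\delta=\hat\delta\gamma$.

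Let $b\in\{0,\infty\}$, and work over $\FF$. If $q_i<a<x_i$, then $q_i<\delta a<a<\delta b$, so $(b,a)$ crosses its image under $\delta$. Likewise, if $y_i<a<p_{i+1}$, it crosses its image under $\hat\delta$. If $a$ lies between the endpoints of a lift of $\gamma$, then $(b,a)\notin\KK$ by (F1). This proves the statements about $\EE$ in (1) and (2).

The maps $\delta$ and $\hat\delta$ have the form $z\mapsto j(uz)$, and such a map fixes $z$ exactly when $u=j(z)/z$. This gives the rest of (1).

In type II, let $j$ be the half-turn that exchanges $(0,\infty)$ and $(p_1,q_1)$. The two corresponding boundary curves of $P$ have equal length. So the perpendicular bisector of the seam between these lines is orthogonal to $(p_0,q_0)$ and to $(p_2,q_2)$. The reflection in this bisector is $jr_1$. Therefore $jr_1r_0=j\gamma$ fixes $q_0$, and $jr_1r_2=j\gamma^{-1}$ fixes $p_2$. This gives the rest of (2).

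In (3), the real interval $[u,u_1]$ misses $E$. It meets a gap, and the endpoints of that gap are in $E$. So it lies in the gap, which is then moderate.

For (4), let $q$ be the left endpoint of a moderate gap; the right endpoint is similar. If $q$ were isolated, (3) would give a moderate gap just to its left. The right endpoint of that gap is in $\EE$ and gaps are disjoint, so this endpoint equals $q$ in $\FF$. Then $q$ is the right end of one axis and the left end of another, contrary to (F2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Replace $\Gamma'$ by the sequence of groups $\Gamma'_k=M_k^{-1}\Gamma'M_k$. By Lemma \ref{dense}, $\KK$ and $\KK'$ now agree near the axis of some separating $\gamma\in\GG$ with $\ell(\gamma)\ge t$. Take coordinates with $\gamma(z)=\lambda z$.

We first show that $(0,\infty)$ is also an axis for $\GG'$. A moderate marking gives pairs of pants with moderate boundary on both sides of $\gamma$. By Lemma \ref{gaps}(1), there are $a^-<0<a^+$ with $(0,\lambda^na^\pm)\in\KK$ for all $n$. For large $n$ these geodesics are in $\KK'$. A moderate change of coordinates shifts the valuations of small distances from a given boundary point by a constant. So Lemma \ref{spiral} applies on $S'$, and $\infty$ is fixed by a nontrivial element of $\GG'$. If its other fixed point were not $0$, then $(0,\lambda^na^\pm)$ would violate (F3) for one sign and large $n$.

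Thus $(0,\infty)$ is the axis of a primitive element $\gamma'(z)=\lambda'z$ of $\GG'$, with $\lambda'>1$. The closed geodesic $\gamma'$ is simple. Indeed, by (F2) a self-intersection would give two $\GG'$-translates of $(0,\infty)\in\KK'$ that cross over $\FF$.

The sets $\{a:(0,a)\in\KK\}$ and $\{a:(0,a)\in\KK'\}$ agree for large $|a|$. They are invariant under the moderate powers of $\lambda$ and of $\lambda'$ respectively. These multiplications commute, so the sets agree everywhere. The same holds with $\infty$ in place of $0$. Hence $\EE=\EE'$.

By Lemma \ref{gaps}, each moderate gap of either surface overlaps a moderate gap of the other. Neither of the two contains an endpoint of the other, because these endpoints are not isolated in $\EE$. So the two surfaces have the same moderate gaps.

Since $\gamma$ separates, all its gaps have type I. Each moderate gap therefore contains exactly two points of $\EE$ and has invariant $\Lambda=\lambda$. If $\gamma'$ were nonseparating, a moderate marking would give it moderate gaps of both types. Then $\lambda'=\lambda=\lambda'^2$, which is impossible. So $\gamma'$ separates, $\gamma'=\gamma$, and all the elements $\delta_{q,x,y}$ of Lemma \ref{gaps}(1) lie in $\GG'$. The same applies on the other side of the axis.

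Let $\psi:\pi_1\Sigma\to\GG$ be a moderate marking for $\gamma$. The group $\pi_1\Sigma$ is generated by simple loops based on the separating curve, each of which is an essential arc in one of the two sides. The image of such an arc spans, together with $\gamma$, a pair of pants with moderate boundary. The corresponding element of $\GG$ carries $(0,\infty)$ to a line $(x_i,y_i)$ of this pair of pants, so it lies in $\delta_{q_i,x_i,y_i}\langle\gamma\rangle$. Hence $\psi(\pi_1\Sigma)\subset\GG'$.

Now fix $h\in\Gamma$ and write $h=s_1\cdots s_m$ as in Lemma \ref{marking}(2). Put $h_i=s_1\cdots s_i$. The $s_i$ come from a fixed finite subset of $\pi_1\Sigma$. So $s_i\varepsilon_i\in\Gamma'_k$ for isometries $\varepsilon_i$ whose distance from the identity is negligible, uniformly in $i$. Then
\[
s_1\varepsilon_1\cdots s_m\varepsilon_m=(h_1\varepsilon_1h_1^{-1})\cdots(h_m\varepsilon_mh_m^{-1})\,h
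\]
lies in $\Gamma'_k$. It converges to $h$, since $m\le e^{O(t)}$ and the $h_i$ are uniformly moderate.

As $\Gamma'$ is cocompact, we can choose the $M_k$ bounded without changing $\Gamma'_k$. Let $M_\infty$ be their limit. Discreteness gives $\Gamma\subset M_\infty^{-1}\Gamma'M_\infty$. The two surfaces have equal area, so the two groups are equal.
\end{proof}

\section{Proof of Theorem \ref{size}}
\subsection{The upper bound}
Call two geodesics of $K$ \emph{$T$-equivalent} if, among the triangles that meet the disc of radius $T$ about $o$, they cross the same ones in the same order. The class of a geodesic passing near $o$ is a \emph{cylinder of depth $T$}. It has diameter at most $Ce^{-T}$, and it splits into at most $C$ cylinders of depth $T+1$. By Lemma \ref{words}, there are at most $CT^D$ cylinders of depth $T$.

A \emph{piece of depth $T$} is a product $U\times V$ of two such cylinders that contains a pair crossing near $o$ at an angle in $I$. For large $T$ all pairs in a piece cross, and its \emph{image} $\theta(U\times V)\subset\Ab(S)$ has diameter at most $Ce^{-T}$. There are at most $CT^{2D}$ pieces, and their images cover $\Ab(S)\cap I$. Since $2D=12g-10$, this is the upper bound.

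\subsection{The lower bound}
Two pairs of geodesics can have nearly the same angle because the changes of two endpoints cancel. We use entropy to limit the number of such cancellations.

Choose small open sets $O_1,O_2\subset T^1\HH$ near $o$, which we identify with their images in $T^1S$. We require that each contains a vector tangent to a simple closed geodesic, and that every geodesic through $O_1$ crosses every geodesic through $O_2$ at an angle in $I$. Let $x,y$ be independent with law $m_T$. By \eqref{mass}, for large $T$ the event $(x,y)\in O_1\times O_2$ has probability at least some $c_0>0$.

Read the itinerary from a uniformly chosen edge crossing of the oriented simple closed geodesics of length at most $T$. This is a stationary process. Let $H_j$ be the conditional entropy of a letter given the preceding $2^j$ letters. Conditional entropy decreases as the known past grows. So the chain rule and Lemma \ref{words} give, uniformly in $T$,
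\begin{equation}\label{entropy}
\sum_{j=1}^J2^{j-1}H_j\le\log\bigl(C(2^J+1)^D\bigr)\le CJ .
\end{equation}

Fix $0<\eta<1/2$, and condition on the $2^j$ letters that precede a crossing. Call the crossing \emph{$j$-rare} if its letter has conditional probability less than $\eta$. Call it \emph{$j$-critical} if the other possible letter has conditional probability at least $\eta$. By Markov's inequality, these events have probabilities at most $H_j/\log(1/\eta)$ and $H_j/\eta$ respectively. Up to a constant factor, the same bounds hold for the $m_T$-expected numbers of such crossings per unit length.

Consider the four rays with initial vectors $x,-x,y,-y$. Choose $C_1$ so that a segment of length $C_12^j$ has more than $2^{j+1}$ letters. Call a crossing at time $s$ on one of the rays \emph{rare} if it is $j$-rare for some $j\ge1$ with $C_12^j\le s\le C_12^{j+2}$. Define \emph{critical} in the same way. Let $R$ be a large constant, independent of $\eta$ and $T$. Call $(x,y)$ \emph{typical} if
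\begin{itemize}
\item[(a)] the four rays have at most $C_2\log T/\log(1/\eta)$ rare crossings up to time $2T$;
\item[(b)] no two different rays have critical crossings at times $s,s_1\ge s_0$ with $|s-s_1|\le R$.
\end{itemize}
By \eqref{entropy}, we can choose $C_2$, independently of $\eta$ and $T$, so that (a) fails with probability at most $c_0/4$.

For (b), fix $j$. Count the $i$-critical crossings with $|i-j|\le3$ on the four geodesics through $\pm x,\pm y$, at times $|s|\le C2^j$. By \eqref{entropy}, there are more than $2^{j/4}$ of them with probability at most $Cj2^{-j/4}/\eta$. Now flow $x$ and $y$ for independent times $u,u_1$, uniform in $[0,2^j]$. This preserves their joint law. For two crossings belonging to different rays, it changes the difference of their times by $\pm2u$, $\pm2u_1$ or $\pm u\pm u_1$. The new difference lies in $[-R,R]$ with probability at most $C2^{-j}$.

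So (b) fails at scale $j$ with probability at most $Cj2^{-j/4}/\eta+C2^{-j/2}$. This is summable. We can therefore choose $s_0=s_0(\eta)$, independently of $T$, so that (b) fails with probability at most $c_0/4$.

Each pair of geodesics through $O_1\times O_2$ has probability at most $CT^{-2D}$. So at least $cT^{2D}$ different pairs of geodesics come from a typical $(x,y)\in O_1\times O_2$. Choose one such $(x,y)$ for each. Let $\mathcal F$ be the set of those pairs whose angle lies in a given interval of length $e^{-3T}$.

Let $z\neq z_1$ belong to $\mathcal F$, and let $s$ be the first time at which a ray of $z$ parts from the corresponding ray of $z_1$. By (P), $s\le T+C$. Suppose that $s\ge s_0+C$. By \eqref{part}, the change of this endpoint changes the angle by an amount $\asymp e^{-s}$. The total change is at most $e^{-3T}$, so a second ray must part by time $s+C$.

At each of these two partings, $z$ and $z_1$ have the same preceding letters and different next letters. So either the crossing of $z$ is rare, or that of $z_1$ is critical. If $R$ was chosen large enough, (b) does not allow the second alternative at both partings. Hence $z$ has a rare crossing within $C$ of time $s$.

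View $\mathcal F$ as a set of leaves in the tree of pieces of integer depth at most $2T$. This tree has bounded degree. By (a) and the last paragraph, in the subtree spanned by $\mathcal F$ each leaf has at most $C(s_0+\log T/\log(1/\eta))$ branching ancestors. Therefore
\[
\#\mathcal F\le C^{s_0}\,T^{C/\log(1/\eta)} .
\]
Since $\eta$ is arbitrary, at least $T^{2D-o(1)}$ intervals of length $e^{-3T}$ are needed to cover $\A(S)\cap I$. \qed

\section{Matching the two surfaces}
From now on we assume the hypothesis of the Main Theorem. Shrink $I$ so that its closure lies in $(0,\pi)$, and write $A=\Ab(S)\cap I=\Ab(S')\cap I$. By Theorem \ref{size}, the surfaces have the same genus.

\begin{prop}\label{match}
For a suitable sequence $t_k\to\infty$ there are balls $\UU,\VV\subset\KK$ and $\UU',\VV'\subset\KK'$ with the following properties.

$(1)$ The angle $\theta$ maps $\UU\times\VV$ and $\UU'\times\VV'$ bijectively onto the same set $\JJ\subset\FF$, and it preserves the sizes of distances. These angles are bounded away from $0$ and $\pi$.

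$(2)$ In either product, consider for each of the four endpoints the set of sizes of the nonzero differences between its values. These four sets are pairwise disjoint.

$(3)$ For each $r$, finitely many sets of diameter at most $e^{-rt}$ cover $\JJ$.
\end{prop}

Put $\kappa=1/(20D)$ and $T_1=T^{1+\kappa}$. For a cylinder $U$, let $B^+(U,r)$ be the set of numbers $-\log|a-a_1|$ that are at most $r$, where $a,a_1$ are forward endpoints of geodesics in $U$. Define $B^-(U,r)$ with backward endpoints. If $U$ contains $n$ cylinders of depth $r+C$, then each of these sets is covered by $n^2$ unit intervals.

Call a piece $U\times V$ of depth $3T$ \emph{good} if the four sets $B^\pm(U,T_1)$, $B^\pm(V,T_1)$ are pairwise at distance at least $\log T$.

\begin{lem}\label{good}
At most $CT^{2D-1/20}$ pieces of depth $T$ contain a piece of depth $3T$ that is not good.
\end{lem}
\begin{proof}
Call a cylinder of depth $T$ \emph{light} if it contains at most $T^{1/10}$ cylinders of depth $2T_1$. At most $CT_1^DT^{-1/10}=CT^{D-1/20}$ cylinders are not light. So we may restrict to products of light cylinders.

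Fix a light $V_0$. By symmetry, it suffices to count the light $U_0$ that contain a cylinder $U$ of depth $3T$ for which one of the sets $B^\pm(U,T_1)$ comes within $\log T$ of the other, or of one of the sets $B^\pm(V_0,T_1)$.

Given such $U\subset U_0$, choose a geodesic in $U$. For each integer $u\in[0,T/2]$, go a distance $u$ forward from its point nearest $o$, and bring the point reached back near $o$ by an element of $\Gamma$. The image of $U$ lies in a cylinder $W$ of depth $2T$, and $W$ lies in the image of $U_0$. Since $U_0$ is light, each set $B^\pm(W,T_1+T)$ is covered by $T^{1/5}$ unit intervals. Moreover, if $r\in B^\pm(U,T_1)$, then $r\mp u$ is within $C$ of $B^\pm(W,T_1+T)$.

For a given $W$, the assumption on $U$ therefore leaves at most $CT^{2/5}\log T$ values of $u$. The pair $(W,u)$ determines $U_0$ up to $C$ choices. There are at most $CT^D$ cylinders $W$, and each $U_0$ gives at least $T/2$ pairs. So there are at most $CT^{D-3/5}\log T$ such $U_0$. Summing over $V_0$ finishes the proof.
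\end{proof}

\begin{proof}[Proof of Proposition \ref{match}]
Write $J(x,t)=[x-e^{-t},x+e^{-t}]$. Theorem \ref{size} gives $T^{2D-o(1)}$ disjoint intervals $J(x,T)\subset I$ with $x\in A$. The image of a piece of depth at least $T$ meets at most $C$ of them. By Lemma \ref{good} and averaging, one of these intervals, $J(x_0,T)$, meets the images of only $T^{o(1)}$ pieces of depth $3T$ from the two surfaces, and all of these pieces are good. In the rest of the proof, ``piece'' means one of them.

Fix an integer $N\ge2$ and let $T$ be large. We shrink an interval $J(x,t)$ with $x\in A$, starting from $J(x_0,4T)$. Let $m$ and $m'$ be the numbers of pieces from $S$ and from $S'$ whose images meet it. Let $n$ be the largest cardinality of an $e^{-T_1}$-separated subset of $A\cap J(x,t)$. These numbers are at least $1$ and never increase. Initially $m,m'\le T^{o(1)}$ and $n\le T^{3D}$.

For each integer $r\in[2,N]$, let $Y_r$ be a maximal $3e^{-rt}$-separated subset of $A\cap J(x,t+1)$. The intervals $J(y,rt)$, $y\in Y_r$, lie in $J(x,t)$ and are at least $e^{-rt}$ apart. Put $C_0=9D/\kappa$. As long as $Nt\le T_1$, proceed as follows.
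\begin{itemize}
\item[(a)] If $\#Y_r>r^{C_0}$ for some $r$, pass to an interval $J(y,rt)$, $y\in Y_r$, for which $n$ is divided by at least $r^{C_0}$.
\item[(b)] Otherwise, suppose that on one of the surfaces no piece has an image that meets every $J(y,Nt)$, $y\in Y_N$. By the pigeonhole principle, we can pass to one of these intervals so that $m$ or $m'$ is multiplied by at most $1-N^{-C_0}$.
\end{itemize}
Together, the steps (a) multiply $t$ by at most $T^{\kappa/3}$. There are $o(\log T)$ steps (b), and they multiply $t$ by $T^{o(1)}$. So we reach $t\le T^{1+\kappa/2}$ at which neither step applies. Then $\#Y_r\le r^{C_0}$ for all $r\le N$. Also, there are pieces $Q$ from $S$ and $Q'$ from $S'$ whose images come within $4e^{-Nt}$ of every point of $A\cap J(x,t+1)$.

Carry this out with $N=k$ and $T=T_k\to\infty$, and form $\FF$ from the resulting $t_k$. Note that $e^{-T_1}$ is negligible. Let $\JJ$ consist of the $y\in\FF$ that are represented by sequences in $A$ and satisfy $v(y-x)\ge2$. The bounds on $\#Y_r$ give (3).

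Every point of $\JJ$ is the angle of a sequence in $Q$. Choose such a sequence $(\xi,\zeta)$ for $x$, and let $\UU$ and $\VV$ be the balls $v(d)\ge2$ about $\xi$ and $\zeta$. Since $t\ge4T$, all points of $\UU\times\VV$ are represented in $Q$. Define $\UU'$ and $\VV'$ from $Q'$ in the same way.

Goodness gives (2), even for arbitrary sequences in $Q$. So, for two such sequences that are distinct over $\FF$, one of the four endpoint differences has larger size than the others. By the mean value theorem, the difference of the angles has this same size. The same holds for $Q'$, and (1) follows.
\end{proof}

\section{Proof of the Main Theorem}
We must show that the two product structures on $\JJ$ agree locally. The next lemma prevents a ball of $\KK$ from being a product of two sets without isolated points.

\begin{lem}\label{isolated}
In every ball there is a geodesic $\xi$ for which there exists $\epsilon>0$ such that $\dens B(\xi)\ge2\epsilon$, while $\dens B(\xi_1)<\epsilon$ for all $\xi_1\ne\xi$ close enough to $\xi$.
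\end{lem}
\begin{proof}
By Lemma \ref{dense}, the ball contains the axis $(\gamma_-,\gamma_+)$ of a nonseparating $\gamma\in\GG$, where $\gamma_+$ is attracting and $l=\lim\ell(\gamma)/t\ge1$. Put $\epsilon=1/(2l)$. Let $L$ be the constant of Lemma \ref{spiral} for $\epsilon/2$.

A moderate marking gives a pants decomposition $\gamma=\alpha_1,\dots,\alpha_{3g-3}$ with lengths at most $C_3t$. It also gives a moderate simple curve that crosses $\gamma$ once and crosses each other $\alpha_i$ a positive and bounded number of times. Base this curve at its intersection with $\gamma$ to get $\beta\in\GG$. All the elements $\beta\gamma^n$ represent simple curves. Their axes converge to
\[
\xi=(\gamma_-,\beta\gamma_+),
\]
which therefore lies in $\KK$. It crosses a lift of each $\alpha_i$ with $i\ge2$.

Twist $\beta$ about each of these $\alpha_i$ a number of times $\lceil Rt/\ell(\alpha_i)\rceil$, with $R$ large. The curve remains moderate. By Lemma \ref{twist}, $\xi$ now has projection greater than $(L+2C_3+1)t$ to a lift of each $\alpha_i$. This is automatic for $i=1$. Finally, replace $\beta$ by $\gamma^m\beta$ with $m$ large, so that $\xi$ lies in the given ball.

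In coordinates with $\gamma(z)=\lambda z$, no matrix entry of $\beta$ vanishes in $\FF$, by (F2). The fixed point equation then shows that the endpoints of the axis of $\beta\gamma^n$ differ from those of $\xi$ by nonzero constants times $\lambda^{-n}$, to leading order. So $B(\xi)$ contains an infinite arithmetic progression with difference $l$. Hence $\dens B(\xi)\ge2\epsilon$.

Now let $\xi_1$ be close to $\xi$, so that it has the crossings and the long projections just described. Suppose that $\dens B(\xi_1)\ge\epsilon$. By Lemma \ref{spiral}, an endpoint of $\xi_1$ is fixed by some $\alpha$ with $\ell(\alpha)\le Lt$, which we may take to be primitive. By (F1) and (F2), $\alpha$ is simple, and $\xi_1$ crosses no $\GG$-translate of its axis.

Suppose that $\alpha$ crosses some $\alpha_i$. Then a lift of $\alpha$ crosses the chosen lift of $\alpha_i$, with projection less than $(L+C_3)t$ by (P). A power of $\alpha_i$ moves this projection inside that of $\xi_1$. The translated lift then crosses $\xi_1$, which is impossible.

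So $\alpha$ is one of the $\alpha_i$. As $\xi_1$ crosses those with $i\ge2$, it is $\gamma$. Thus $\xi_1$ crosses neither the axis of $\gamma$ nor that of $\beta\gamma\beta^{-1}$. By (F3) it shares an endpoint with each of them. Since it is close to $\xi$, it equals $\xi$.
\end{proof}

\subsection*{Matching the factors}
Take the balls of Proposition \ref{match}. Write $\Z(\cdot)$ for the set of sizes of the nonzero distances in a set. Then
\[
\Z(\JJ)=\Z(\UU)\sqcup\Z(\VV)=\Z(\UU')\sqcup\Z(\VV').
\]
Let $y\in\JJ$ and $s\in\Z(\JJ)$. Divide the points of $\JJ$ whose distance from $y$ has size at most $s$ into clusters, putting two points together if their distance has size less than $s$. By Proposition \ref{match}(3) there are finitely many clusters, and the order of $\FF$ orders them. Let $c_y(s)$ be the rank of the cluster of $y$, and call the function $c_y$ the \emph{code} of $y$. For $y\neq y_1$, the size of $y-y_1$ is the largest $s$ with $c_y(s)\ne c_{y_1}(s)$.

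Suppose that $y=\theta(\xi,\zeta)$ and $s\in\Z(\UU)$. By Proposition \ref{match}(2), the clusters are distinguished by one particular endpoint of the first geodesic. They are ordered by the position of that endpoint, since the corresponding partial derivative of $\theta$ has constant sign. So $c_y(s)$ depends only on $\xi$. Likewise, for $s\in\Z(\VV)$ it depends only on $\zeta$.

Consequently, if we replace the values of a code on $\Z(\UU)$ by those of another code, we again get a code. Codes are defined from $\JJ$ alone, so the same is true for $\Z(\UU')$. Combining these two operations shows that it is true for $\Z(\UU)\cap\Z(\UU')$. Thus $\UU$ is a product $X_1\times X_2$. Distances in $X_1$ have sizes in $\Z(\UU')$, distances in $X_2$ have sizes in $\Z(\VV')$, and the size of a distance in $\UU$ is the larger of the two.

Let $\xi=(x_1,x_2)\in\UU$ and $\epsilon$ be given by Lemma \ref{isolated}. Up to a bounded set, $B(\xi)$ is the union of the valuations of distances from $x_1$ in $X_1$ and from $x_2$ in $X_2$. One of these two sets, say the second, has density at least $\epsilon$. Then $\dens B((x,x_2))\ge\epsilon$ for every $x\in X_1$, so $x_1$ is isolated in $X_1$.

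It follows that, for some ball $\UU_1\subset\UU$, the set $\Z(\UU_1)$ lies entirely in $\Z(\UU')$ or entirely in $\Z(\VV')$. There is a ball $\VV_1\subset\VV$ with the same property, and we give the two balls the same radius. Through $\JJ$, the product $\UU_1\times\VV_1$ corresponds to a product of balls $\UU_1'\times\VV_1'$. Neither of these is a point. So, after exchanging $\UU'$ and $\VV'$ if necessary, $\Z(\UU_1)=\Z(\UU_1')$ and $\Z(\VV_1)=\Z(\VV_1')$. Comparing codes on these two sets gives bijections $\phi_1:\UU_1\to\UU_1'$ and $\phi_2:\VV_1\to\VV_1'$ with
\begin{equation}\label{equal}
\theta(\phi_1\xi,\phi_2\zeta)=\theta(\xi,\zeta)\qquad\text{for all }\xi\in\UU_1,\ \zeta\in\VV_1 .
\end{equation}

\subsection*{The isometry}
Every ball is Zariski dense in $\mathbb P^1\times\mathbb P^1$ over $\FF$. Indeed, by Lemma \ref{dense} and (F2), it contains infinitely many axes of separating curves, with distinct backward endpoints. By Lemma \ref{gaps}(1), each such endpoint is shared by infinitely many geodesics of the ball, namely the $(0,\lambda^ny_i)$ for large $n$.

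In the hyperboloid model, identify an oriented geodesic with its unit normal in $\FF^{2,1}$, so that $\cos\theta(\xi,\zeta)=\langle\xi,\zeta\rangle$. All four balls span $\FF^3$. Apply \eqref{equal} to three geodesics $\zeta$ whose images under $\phi_2$ form a basis. This shows that $\phi_1$ is the restriction of a linear map $M$.

The identity $\langle M\xi,M\xi\rangle=\langle\xi,\xi\rangle$ holds on $\UU_1$. By Zariski density it holds for all unit vectors, and by homogeneity for all vectors. Therefore
\[
M\in\mathrm O(2,1)(\FF)=\{\pm1\}\times\mathrm{PGL}_2(\FF).
\]
The sign only reverses the orientation of geodesics, and this preserves $\KK'$. So an element of $\mathrm{PGL}_2(\FF)$ maps $\UU_1$ onto a ball of $\KK'$. By Theorem \ref{local}, $S$ and $S'$ are isometric. \qed

\section{Appendix}
The two lemmas below use standard train track and cell decomposition arguments.

\subsection{Closing a simple segment}
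\begin{lem}\label{closing}
Each word of length $n$ that occurs in $K$ occurs in a simple closed geodesic of length at most $Cn$.
\end{lem}
\begin{proof}
Finite parts of itineraries are locally constant on $K$, so the word occurs in a simple closed geodesic $\gamma$. We may assume that $\gamma$ has more than $n$ crossings. The word is then spelled by an embedded arc $\sigma\subset\gamma$.

Fix a large integer $m$, depending only on the triangulated surface. On each edge, group the crossings of $\gamma$ into blocks. Each crossing of $\sigma$ is a block by itself. Two other crossings are in the same block if no crossing of $\sigma$ separates them and their strands cross the same edges for $m$ steps on both sides. Since $\gamma$ is simple, the blocks are intervals in the order along the edge, and there are at most $Cn$ of them. Collapse each block to a point, and each family of parallel arcs between two blocks to a branch. We get an embedded train track with at most $Cn$ branches that carries $\gamma$.

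Among the train paths that close up $\sigma$ without running through it, take a shortest one. It uses each branch at most once in each direction. Together with $\sigma$, it defines weights at most $2$ that satisfy the switch conditions and equal $1$ on $\sigma$. In the associated multicurve, the component containing $\sigma$ is a simple closed curve with at most $Cn$ crossings.

Adjacent blocks are joined by an arc of $\gamma$, so the words of $2m+1$ letters that they record overlap consistently. Hence any $2m+1$ consecutive letters of the new curve occur in $\gamma$. For large $m$, the corresponding strands form a pseudo-orbit of the geodesic flow with very small jumps. The closed geodesic that shadows it keeps away from the vertices and has the same itinerary. It is homotopic to our curve, so it is simple.
\end{proof}

\subsection{Moderate markings}
\begin{lem}\label{marking}
Let $\gamma\in\GG$ represent a simple closed geodesic. There are a fixed surface $\Sigma$, a based simple closed curve $\gamma_0\subset\Sigma$, and homeomorphisms $\Sigma\to S$ inducing isomorphisms $\psi_k:\pi_1\Sigma\to\Gamma$ with $\psi_k(\gamma_0)=\gamma_k$, such that the following hold.

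$(1)$ Each fixed element of $\pi_1\Sigma$ has moderate image.

$(2)$ There is a finite set $F\subset\pi_1\Sigma$ such that each fixed $h\in\Gamma$ is a product of at most $e^{O(t)}$ elements of $\psi_k(F)$, with all partial products moving $o$ by $O(t)$, uniformly.
\end{lem}
\begin{proof}
The union of $\gamma$ and the edges of the triangulation is a graph of length $O(t)$ whose faces are discs. As long as possible, delete an edge outside $\gamma$ that separates two different faces. At most two faces remain. Prune the free ends and suppress the vertices of valence two. By Euler's formula, the resulting graph $G_k\supset\gamma$ has boundedly many edges.

Choose a vertex on $\gamma$, and lift it to a point $w$ of the axis within $O(t)$ of $o$. There are finitely many topological types of such configurations, so the type is constant for almost every $k$. This gives $\Sigma$, a graph $G\subset\Sigma$, and the maps $\psi_k$. A fixed loop is homotopic to a fixed edge path in $G$, which proves (1).

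Let $F$ consist of the generators of $\pi_1\Sigma$ given by a spanning tree of $G$, together with their inverses. The faces of the lift of $G_k$ to $\HH$ have diameter $O(t)$. Follow the boundaries of the faces that meet the segment from $w$ to $hw$, and erase loops. This gives an embedded edge path from $w$ to $hw$ that stays within $O(t)$ of $o$. By discreteness of $\Gamma$, it has at most $e^{O(t)}$ edges. Reading off the generators along it proves (2).
\end{proof}

\begin{thebibliography}{ALLM}

\bibitem[ALLM]{ALLM}
T.~Aougab, M.~Lahn, M.~Loving, N.~Miller,
\emph{Unmarked simple length spectral rigidity for covers.}
arXiv:2210.16706.

\bibitem[BCK]{BCK}
H.~Baik, I.~Choi, D.~M.~Kim,
\emph{Simple length spectra as moduli for hyperbolic surfaces and rigidity of length identities.}
arXiv:2012.05652.

\bibitem[BLS]{BLS}
L.~Battista, N.~Le Quellec, J.~Souto,
\emph{A theorem of Wolpert, and some variations.}
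arXiv:2607.12977.

\bibitem[BS]{BS}
J.~S.~Birman, C.~Series,
\emph{Geodesics with bounded intersection number on surfaces are sparsely distributed.}
Topology 24 (1985), 217--225.

\bibitem[FW]{FW}
N.~J.~Fine, H.~S.~Wilf,
\emph{Uniqueness theorems for periodic functions.}
Proc. Amer. Math. Soc. 16 (1965), 109--114.

\bibitem[Ke]{Ke}
S.~Kerckhoff,
\emph{The Nielsen realization problem.}
Ann. of Math. (2) 117 (1983), 235--265.

\bibitem[KT]{KT}
L.~Kramer, K.~Tent,
\emph{Asymptotic cones and ultrapowers of Lie groups.}
Bull. Symbolic Logic 10 (2004), 175--185.

\bibitem[LR]{LR}
A.~H.~Lightstone, A.~Robinson,
\emph{Nonarchimedean fields and asymptotic expansions.}
North-Holland, 1975.

\bibitem[Mc1]{Mc1}
G.~McShane,
\emph{Simple geodesics and a series constant over Teichm\"uller space.}
Invent. Math. 132 (1998), 607--632.

\bibitem[Mc2]{Mc2}
G.~McShane,
\emph{Geodesic intersections and isoxial Fuchsian groups.}
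arXiv:1709.08958.

\bibitem[Mi1]{Mi1}
M.~Mirzakhani,
\emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces.}
Invent. Math. 167 (2007), 179--222.

\bibitem[Mi2]{Mi2}
M.~Mirzakhani,
\emph{Growth of the number of simple closed geodesics on hyperbolic surfaces.}
Ann. of Math. (2) 168 (2008), 97--125.

\bibitem[Mo1]{Mo1}
S.~Mondal,
\emph{Rigidity of length-angle spectrum for closed hyperbolic surfaces.}
arXiv:1701.08829.

\bibitem[Mo2]{Mo2}
S.~Mondal,
\emph{An arithmetic property of the set of angles between closed geodesics on hyperbolic surfaces of finite type.}
arXiv:1703.02478.

\bibitem[NS]{NS}
M.~Neumann-Coto, P.~Scott,
\emph{A geometric property of closed geodesics on hyperbolic surfaces.}
arXiv:1905.10722.

\bibitem[Su]{Su}
T.~Sunada,
\emph{Riemannian coverings and isospectral manifolds.}
Ann. of Math. (2) 121 (1985), 169--186.

\bibitem[V]{V}
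M.-F.~Vign\'eras,
\emph{Vari\'et\'es riemanniennes isospectrales et non isom\'etriques.}
Ann. of Math. (2) 112 (1980), 21--32.

\bibitem[W]{W}
S.~Wolpert,
\emph{The length spectra as moduli for compact Riemann surfaces.}
Ann. of Math. (2) 109 (1979), 323--351.

\bibitem[ZB]{ZB}
X.~Zhu, F.~Bonahon,
\emph{The metric space of geodesic laminations on a surface: I.}
Geom. Topol. 8 (2004), 539--564.

\end{thebibliography}
\end{document}
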